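\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{hypothesis*}{Main Hypothesis}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GaL}{\Gamma\mathrm{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\AGL}{\mathrm{AGL}}
\newcommand{\ASL}{\mathrm{ASL}}
\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\Ree}{\mathrm{Ree}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\nl}{\trianglelefteq}
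\newcommand{\step}[2]{\par\medskip\noindent$\mathbf{#1}^\circ$. \emph{#2}\par\smallskip}

\begin{document}

\title{$s$-arc transitive graphs with infinite vertex stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be a connected graph of finite valency at least $3$, and let $G\le \Aut(\Delta)$ be transitive on the $s$-arcs but not on the $(s+1)$-arcs of $\Delta$. Weiss proved in 1981 that $s\le 5$ or $s=7$, provided the vertex stabilizers in $G$ are finite. We show that these stabilizers are always finite when $s\ge 4$. Hence Weiss's theorem holds without the proviso, and the regular trees are the only connected $8$-arc transitive graphs of finite valency at least $3$.
\end{abstract}

\maketitle

\section{Introduction}

Graphs in this paper are connected and simple, and they may be infinite. An \emph{$s$-arc} of a graph $\Delta$ is a sequence $(x_0,\dots,x_s)$ of vertices in which consecutive terms are adjacent and $x_{i-1}\ne x_{i+1}$ for $0<i<s$. When a subgroup $G$ of $\Aut(\Delta)$ has been specified we call $\Delta$ a \emph{$G$-graph}. We write $\Delta(z)$ for the set of neighbours of a vertex $z$, $G_z$ for the stabilizer of $z$, and $G_z^{[1]}$ for the kernel of $G_z$ on $\Delta(z)$. We say that a $G$-graph $\Delta$ is
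\begin{itemize}
\item[-] \emph{thick} if $|\Delta(z)|\ge 3$ for all vertices $z$;
\item[-] \emph{of finite valency} if $\Delta(z)$ is finite for all vertices $z$;
\item[-] \emph{$s$-arc transitive} if $G$ has a single orbit on the $s$-arcs;
\item[-] \emph{$s$-transitive} if it is $s$-arc transitive but not $(s+1)$-arc transitive.
\end{itemize}

Tutte \cite{Tutte} showed that a finite cubic $s$-transitive graph has $s\le 5$. Using the classification of the finite $2$-transitive groups, Weiss \cite{Weiss} showed that a finite thick $s$-transitive $G$-graph has $s\le 5$ or $s=7$. Van Bon and Stellmacher \cite{BS} obtained the bound $s\le 9$ for locally $s$-arc transitive graphs, where $G$ may have two orbits on the vertices. All three theorems apply to infinite graphs as long as $G_z$ is finite, and their proofs depend on this finiteness.

The automorphism group of an infinite graph of finite valency may well have infinite vertex stabilizers. The regular trees are examples, and they are $s$-arc transitive for every $s$. This raises the question of whether Weiss's bound holds for every other thick graph of finite valency. The answer is known to be positive in the following cases.
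\begin{itemize}
\item[-] $\Delta$ has more than one end. Thomassen and Woess \cite{TW} proved that $2$-arc transitivity already forces such a graph to be a tree.
\item[-] $\Delta$ has polynomial growth. This is due to Seifter \cite{Seifter}.
\item[-] $\Delta$ is cubic. \'Arnad\'ottir, Lederle and M\"oller \cite{ALM} showed, by Tutte's method, that an arc transitive group with infinite vertex stabilizers is then $s$-arc transitive for all $s$.
\item[-] The group induced by $G_z$ on $\Delta(z)$ is $2$-transitive with non-abelian simple point stabilizers. This follows from work of Burger and Mozes \cite[Section 3.3]{BM}; see also Radu \cite{Radu}.
\end{itemize}
For one-ended graphs in general we know of no earlier bound on $s$, even one that depends on the valency. Our main theorem answers the question in full.

\begin{theorem}\label{thm:main}
Let $\Delta$ be a thick, $4$-arc transitive $G$-graph of finite valency. If the vertex stabilizers in $G$ are infinite, then $\Delta$ is a tree and $G$ is transitive on the $s$-arcs of $\Delta$ for every $s$.
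\end{theorem}

Example~\ref{ex:sharp} shows that $4$ cannot be replaced by $3$. Together with Weiss's theorem, Theorem~\ref{thm:main} has the following consequences.

\begin{corollary}\label{cor:weiss}
A thick, $s$-transitive $G$-graph of finite valency has $s\le 5$ or $s=7$. In particular, every thick, $8$-arc transitive graph of finite valency is a tree.
\end{corollary}

\begin{corollary}\label{cor:tree}
Let $\Delta$ be a thick regular tree of finite valency. A closed vertex transitive subgroup of $\Aut(\Delta)$ is $2$-transitive on the ends of $\Delta$ if and only if it is transitive on the $8$-arcs. These subgroups form an open and closed subset of the Chabauty space of $\Aut(\Delta)$.
\end{corollary}

That this subset is closed was observed by Caprace and Radu \cite{CR}; the new assertion is that it is open.

Our starting point is an argument of van Bon and Parker on graphs of pushing up type. Put $Q_z=O_p(G_z^{[1]})$ and $L_x=\langle Q_u\mid u\in\Delta(x)\rangle Q_x$. In \cite[Lemma 2.5]{BP} they combine the relation $[G_x^{[1]},L_x]\le Q_x$, which comes from \cite{BS}, with the Frattini argument. This shows that certain $p'$-subgroups have transitive normalizers at both ends of an edge, and so are trivial. The argument belongs to the tradition of the Thompson--Wielandt theorem, and it uses finiteness only through Sylow theory. It therefore applies to profinite stabilizers, as we record in Lemma~\ref{lem:prop}. What is lost for profinite groups is the centre of $Q_x$, on which the amalgam method relies. We replace it by two arguments that exploit the reversal of an arc, Lemmas~\ref{lem:descent} and~\ref{lem:propagate}. Each of them turns a failure of transitivity on long arcs into a restriction on the action of $G_x$ on the ball of radius $2$.

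These lemmas are proved in Section 2, which is independent of the classification of the finite simple groups. The next three sections apply them to the $2$-transitive group $F$ induced by $G_x$ on $\Delta(x)$. Section 3 excludes the unitary, Suzuki and Ree groups, Section 4 the linear groups of dimension at least $3$, and Section 5 the affine groups. In Section 6 we go through the remaining $2$-transitive groups and deduce the results stated above. We do not treat groups with two orbits on the vertices.

We give $\Aut(\Delta)$ the topology of pointwise convergence, so that the vertex stabilizers of a closed subgroup are profinite. As we explain in Section 6, a counterexample to Theorem~\ref{thm:main} leads to the following situation, which is in force in Sections 2 to 5.

\begin{hypothesis*}
The graph $\Delta$ is a regular tree of finite valency $q+1\ge 3$, and $G$ is a closed subgroup of $\Aut(\Delta)$ with infinite vertex stabilizers. The $G$-graph $\Delta$ is $s$-transitive for some $s\ge 4$.
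\end{hypothesis*}

For the standard facts on finite groups, including coprime action, we refer to \cite{KS}. The last term of the derived series of a finite group $K$ is written $K^{(\infty)}$.

\section{Preliminaries}

We begin with the notation.

\begin{notation}\label{not:arcs}
Fix a one-way infinite arc $(x_0,x_1,x_2,\dots)$, and put $x=x_0$ and $y=x_1$. For a set $\Theta$ of vertices, a $1$-arc $(u,v)$ and $i,j\ge 1$,
\begin{align*}
G_\Theta&=\textstyle\bigcap_{t\in\Theta}G_t, \qquad G_\Theta^{[1]}=\bigcap_{t\in\Theta}G_t^{[1]};\\
G_u^{[i]}&=\text{the pointwise stabilizer of the ball of radius $i$ about $u$};\\
\Delta(u,v)&=\Delta(v)\setminus\{u\};\\
B_{u,v}&=\text{the group induced by $G_{u,v}$ on $\Delta(u,v)$};\\
F&=G_x/G_x^{[1]}, \qquad B=B_{x,y};\\
D_j&=G^{[1]}_{x_0,\dots,x_{j-1}};\\
C_j&=\text{the group induced by $D_j$ on $\Delta(x_{j-1},x_j)$};\\
c&=\text{the least $j$ for which $C_j$ is intransitive}.
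\end{align*}
\end{notation}

The group $F$ is $2$-transitive of degree $q+1$, and $B$ is a copy of its point stabilizer acting on the other $q$ points. Since $G_{x_0,\dots,x_s}$ contains $D_s$ and is intransitive on $\Delta(x_{s-1},x_s)$, the number $c$ exists and $c\le s$.

An element of $G$ taking $(x,y)$ to $(u,v)$ identifies $B$ with $B_{u,v}$, and this identification is unique up to an inner automorphism. So for $K\nl B$ there is no ambiguity in saying that a subgroup of $G_{u,v}$ \emph{induces $K$ on $\Delta(u,v)$}.

The first lemma is well known; compare \cite[10.3.3]{KS}.

\begin{lemma}\label{lem:basic}
Let $R\le G_{x,y}$. If $N_{G_z}(R)$ is transitive on $\Delta(z)$ for both $z=x$ and $z=y$, then $R=1$.
\end{lemma}

\begin{proof}
As $\Delta$ is connected, $N_G(R)$ is transitive on the edges. So $R$ fixes both ends of every edge.
\end{proof}

\begin{lemma}\label{lem:Cc}
The following hold.
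\begin{enumerate}[(i)]
\item If $j\le c$, then the stabilizer of any $j$-arc $(u_0,\dots,u_j)$ induces $B$ on $\Delta(u_{j-1},u_j)$.
\item $C_1\ge C_2\ge\dots\ge C_c$ are normal subgroups of $B$.
\item $C_c\ne 1$, and if $C_c$ is a $p$-group, then $G_x^{[c]}$ is a pro-$p$ group.
\end{enumerate}
In particular, $B$ has a non-trivial intransitive normal subgroup, and $q\ge 4$.
\end{lemma}

\begin{proof}
$(i)$. For $i<c$ the subgroup $D_i$ of $G_x^{[1]}$ fixes $x_0,\dots,x_i$ and is transitive on $\Delta(x_{i-1},x_i)$. So $G_x^{[1]}$ is transitive on the $j$-arcs which begin with $(x,y)$, and $G_{x,y}=G_x^{[1]}G_{x_0,\dots,x_j}$. This is the claim for the arc $(x_j,\dots,x_0)$. It follows for all $j$-arcs because $j\le s$.

\medskip\noindent
$(ii)$. Normality follows from (i), as $D_j\nl G_{x_0,\dots,x_j}$. The inclusions hold because $D_{j+1}\le G^{[1]}_{x_1,\dots,x_j}$.

\medskip\noindent
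$(iii)$. Let $i\ge c$ and let $(u_0,\dots,u_i)$ be an arc with $u_0=x$. Then $G_x^{[i]}$ lies in $G^{[1]}_{u_{i-c},\dots,u_{i-1}}$, which induces $C_c$ on $\Delta(u_{i-1},u_i)$. So $G_x^{[i]}/G_x^{[i+1]}$ embeds in a direct power of $C_c$. Both claims follow, since $G_x^{[c]}$ is infinite.

Finally, the orbits of $C_c$ are non-trivial blocks for $B$, so $q$ is composite.
\end{proof}

Next comes the profinite form of the argument in \cite[Lemmas 2.3(i) and 2.5(i)]{BP}.

\begin{lemma}\label{lem:prop}
If $C_c$ is a $p$-group, then $G_{x,y}^{[1]}$ is a pro-$p$ group.
\end{lemma}

\begin{proof}
For a vertex $z$ let $Q_z$ be the largest closed normal pro-$p$ subgroup of $G_z^{[1]}$. It is open by Lemma~\ref{lem:Cc}(iii), and hence non-trivial. Suppose that $Q_y\le G_x^{[1]}$. Then $Q_y\le Q_x$, and reversing $(x,y)$ gives $Q_x=Q_y$, contrary to Lemma~\ref{lem:basic}. So the normal subgroup $L_x=\langle Q_u\mid u\in\Delta(x)\rangle Q_x$ of $G_x$ acts non-trivially on $\Delta(x)$, and therefore transitively.

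For $u\in\Delta(x)$ the groups $Q_u$ and $G_x^{[1]}$ normalize each other. Thus $[G_x^{[1]},Q_u]\le G_x^{[1]}\cap Q_u\le Q_x$, and so
$$[G_x^{[1]},L_x]\le Q_x.$$
Let $R$ be a Sylow $r$-subgroup of $G_{x,y}^{[1]}$, where $r\ne p$. Then $L_x$ normalizes $Q_xR$, and the Frattini argument gives $L_x\le Q_xN_{G_x}(R)$. Hence $N_{G_x}(R)$ is transitive on $\Delta(x)$. The same holds at $y$, and so $R=1$ by Lemma~\ref{lem:basic}.
\end{proof}

We now give the first of the two reversal arguments.

\begin{lemma}\label{lem:descent}
Suppose that $c\ge 3$ and that $C_2=C_{c-1}$ is a solvable group $K$. Then $|K:K'|\ge q$.
\end{lemma}

\begin{proof}
Put $E=\langle G_{x,t}^{[1]}\mid t\in\Delta(x)\rangle$. Then $D_2\le E\le G_x^{[1]}$, and $E$ induces $K$ on $\Delta(x,t)$ for every $t\in\Delta(x)$. For $2\le j\le c-1$ set
\begin{align*}
D_j^-&=\langle D_j\cap G_u^{[1]}\mid u\in\Delta(y,x)\rangle,\\
D_j^+&=\langle D_j\cap G_v^{[1]}\mid v\in\Delta(x_{j-2},x_{j-1})\rangle.
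\end{align*}
An element of $G$ which reverses $(x_0,\dots,x_{j-1})$ normalizes $D_j$ and interchanges $D_j^-$ and $D_j^+$. It follows that $D_j$ induces $K$ on $\Delta(x,u)$ for each $u\in\Delta(y,x)$, and that $D_j^-<D_j$ if and only if $D_j^+<D_j$. When these inclusions are proper we call $j$ \emph{tied}.

Given $K_0\nl B$ with $K'\le K_0<K$, and $t\in\Delta(x)$, the action on $\Delta(x,t)$ yields a homomorphism $\chi_t$ from $E$ onto a copy of the abelian group $K/K_0$. It is trivial on $G_{x,t}^{[1]}$.

\step{1}{If $j$ is tied, then $K_0$ can be chosen so that the maps $\chi_u$, $u\in\Delta(y,x)$, all have the same kernel on $D_j$.}

The group $D_j/D_j^-$ is a non-trivial quotient of the solvable group $K$, so $D_j^-D_j'<D_j$. This subgroup is normalized by $G_{x_0,\dots,x_{j-1}}$, which is transitive on $\Delta(y,x)$. By Lemma~\ref{lem:Cc}(i), it therefore induces one and the same normal subgroup $K_0$ of $B$ on every $\Delta(x,u)$ with $u\in\Delta(y,x)$. Since $D_j^-D_j'$ contains $D_j\cap G_u^{[1]}$, we have $K'\le K_0<K$ and $D_j\cap\ker\chi_u=D_j^-D_j'$.

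\step{2}{$c-1$ is tied.}

For $u\in\Delta(y,x)$ the group $D_{c-1}\cap G_u^{[1]}=G^{[1]}_{u,x_0,\dots,x_{c-2}}$ induces $C_c$ on $\Delta(x_{c-2},x_{c-1})$. So $D_{c-1}^-$ induces $C_c$ there, whereas $D_{c-1}$ induces the transitive group $K$.

\step{3}{If $j\ge 3$ is tied, then so is $j-1$.}

Choose $K_0$ as in $(\mathbf 1^\circ)$ and let $\lambda=(\chi_u)_{u\in\Delta(y,x)}$. This is a homomorphism from $E$ to an abelian group, and each coordinate projection is injective on $\lambda(D_j)\ne 1$.

Suppose that $\lambda(D_{j-1})=\lambda(D_j)$. An element of $D_{j-1}\cap G_u^{[1]}$ has trivial $u$-coordinate, and so lies in $\ker\lambda$. Hence $\lambda(D_{j-1}^-)=1$ and $j-1$ is tied.

Suppose instead that $\lambda(D_{j-1})>\lambda(D_j)$. The group $E\cap G_{x_0,\dots,x_{j-2}}$ is transitive on $\Delta(x_{j-3},x_{j-2})$, because it equals $E$ if $j=3$ and contains $D_{j-2}$ if $j\ge 4$. So $D_{j-1}^+$ is generated by $E$-conjugates of $D_{j-1}\cap G_{x_{j-1}}^{[1]}=D_j$. As $\lambda(E)$ is abelian, $\lambda(D_{j-1}^+)=\lambda(D_j)$, and again $j-1$ is tied.

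\medskip

By $(\mathbf 2^\circ)$ and $(\mathbf 3^\circ)$, the number $2$ is tied. Choose $K_0$ as in $(\mathbf 1^\circ)$ for $j=2$, and put $a=|K:K_0|$, $\mu=(\chi_t)_{t\in\Delta(x)}$ and $M_t=\mu(G_{x,t}^{[1]})$. Then $|M_y|=a$, the $y$-coordinate is trivial on $M_y$, and every other coordinate is injective on $M_y$. Conjugation by $G_x$ gives the corresponding statement for each $M_t$. So the $q+1$ groups $M_t$ intersect pairwise trivially.

For $t\ne y$ the group $G_{x,t}^{[1]}$ induces $K$ on $\Delta(x,y)$. Thus $E=G_{x,t}^{[1]}G_{x,y}^{[1]}$ and $|\mu(E)|=a^2$. We conclude that $(q+1)(a-1)\le a^2-1$, that is, $a\ge q$.
\end{proof}

The second reversal argument needs no assumption on the groups $C_j$.

\begin{lemma}\label{lem:propagate}
Let $(u,x,y)$ be a $2$-arc, $\Sigma=\Delta(x)\setminus\{u,y\}$ and $\Lambda=G_x^{[1]}\cap G_\Sigma^{[1]}$. Then $\Lambda$ is intransitive on $\Delta(x,y)$.
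\end{lemma}

\begin{proof}
Suppose that $\Lambda$ is transitive on $\Delta(x,y)$. As $q\ge 4$, we can pick distinct $t,t'\in\Sigma$. The conjugate of $\Lambda$ which belongs to the $2$-arc $(u,x,t)$ is transitive on $\Delta(x,t)$ and trivial on $\Delta(x,t')$. The same is true with $t$ and $t'$ interchanged. Hence
\begin{equation}\label{eq:product}
G_x^{[1]}\text{ is transitive on }\Delta(x,t)\times\Delta(x,t').
\end{equation}

Let $n$ be maximal such that $\Lambda$ is transitive on the $n$-arcs beginning with $(x,y)$. Then $2\le n\le s$. Choose $g\in G$ mapping $(x_0,\dots,x_n)$ to $(x_{n-1},\dots,x_0,u)$. The vertices $v=t^g$ and $v'=(t')^g$ lie in $\Delta(x_{n-2},x_{n-1})$. Let $\rho$ be the set of pairs in $\Delta(x_{n-1},v)\times\Delta(x_{n-1},v')$ whose two members belong to the same $\Lambda$-orbit.

The set $\rho$ is not empty, as $v'\in v^\Lambda$. It is not the whole product, since otherwise $\Delta(x_{n-1},v)$ would lie in one $\Lambda$-orbit, against the choice of $n$. The group $G_{u,x_0,\dots,x_{n-1},v,v'}$ fixes $u$, $x$ and $y$, so it normalizes $\Lambda$ and preserves $\rho$. Conjugating by $g^{-1}$, we see that $G_{x_0,\dots,x_n,t,t'}$ is intransitive on $\Delta(x,t)\times\Delta(x,t')$.

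However, $G_x^{[1]}=\Lambda\,(G_x^{[1]}\cap G_{x_0,\dots,x_n})$, and $\Lambda$ acts trivially on this product. This contradicts \eqref{eq:product}.
\end{proof}

To apply Lemma~\ref{lem:propagate} we work in the finite group induced on the ball of radius $2$.

\begin{notation}\label{not:ball}
Put $H=G_x/G_x^{[2]}$ and $X=G_x^{[1]}/G_x^{[2]}$, so that $H/X=F$. For $t\in\Delta(x)$ let $H_t=G_{x,t}/G_x^{[2]}$, and let $\pi_t:H_t\to B_{x,t}$ be the natural epimorphism. Its kernel is $T_t=G_t^{[1]}/G_x^{[2]}$. Finally, $J=\langle T_t\mid t\in\Delta(x)\rangle$.
\end{notation}

Observe that $J\nl H$, that $\pi_y(X)=C_1$, and that $T_y$ induces $C_1$ on $\Delta(x)\setminus\{y\}$.

\begin{lemma}\label{lem:normal}
Let $N\nl H$.
\begin{enumerate}[(i)]
\item If $N\not\le X$, then $\pi_y(N\cap H_y)$ is a transitive normal subgroup of $B$.
\item Suppose that $N\le X$ and that $C_1$ is transitive. Then $N^*=(N\cap T_t)(N\cap T_u)$ is the same for all pairs of distinct $t,u\in\Delta(x)$, and $[N,J]\le N^*$.
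\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$. As $N$ is transitive on $\Delta(x)$, some $4$-arc with middle vertex $x$ has both its ends in one $N$-orbit. Since $s\ge 4$, every such $4$-arc has this property. So $N$ is transitive on the vertices at distance $2$ from $x$, and (i) follows.

\medskip\noindent
$(ii)$. The group $T_u$ is transitive on $\Delta(x)\setminus\{u\}$ and has trivial image under $\pi_u$. Hence $\pi_u(N\cap T_t)$ does not depend on $t\ne u$. Neither does its preimage in $N$, which is $(N\cap T_t)(N\cap T_u)$. By symmetry this product does not depend on $u$ either. In particular $N^*\nl H$, and $[N,T_t]\le N\cap T_t\le N^*$ for all $t$.
\end{proof}

We call a subgroup of a direct product $\prod_{t\in\Delta(x)}A_t$ \emph{large} if it projects onto the product of any $q$ of the $q+1$ factors.

\begin{lemma}\label{lem:small}
Let $Y\le X$ be normal in $H$ and put $K_t=\pi_t(Y)$. Suppose that $K_y$ is transitive and that $K_y\le\pi_y(J\cap H_y)$. Then there is a prime $r$ such that, with $A_t=K_t/K_t'K_t^r$, the image $M$ of $Y$ in $W=\prod_{t\in\Delta(x)}A_t$ is not large. In particular, $K_y$ has a quotient of order $r$.
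\end{lemma}

\begin{proof}
Suppose that $M$ is large for every $r$. Then the image of $Y$ in $\prod_t K_t/K_t'$ is large. Let $t\ne y$. As $C_1\ge K_y$ is transitive, Lemma~\ref{lem:normal}(ii) gives
$$\pi_y(Y\cap T_t)=\pi_y(Y^*)\ge [K_y,\pi_y(J\cap H_y)]\ge K_y'.$$
So the image of $Y$ in $K_y\times K_t$ contains $K_y'\times K_t'$, and is therefore the whole group. That is, $\pi_y(Y\cap T_t)=K_y$.

We finish with a familiar commutator argument for subdirect products. The iterated commutator of the $q$ normal subgroups $Y\cap T_t$ of $Y$, with $t\ne y$, lies in each of them, and $\pi_y$ maps it onto the term $\gamma_q(K_y)$ of the lower central series. Hence the image of $Y$ in $\prod_tK_t$ contains $\prod_t\gamma_q(K_t)$. A proper subgroup of a nilpotent group cannot cover its abelianization. So the image of $Y$ in $\prod_tK_t$ is large, which contradicts Lemma~\ref{lem:propagate}.
\end{proof}

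In Lemma~\ref{lem:small}, conjugation makes $W$ an $\FF_rH$-module whose factors $A_t$ are permuted by $H$, and $M$ is a submodule which projects onto each factor. We have two ways to show that such a submodule is large. First, if the factors are irreducible and pairwise non-isomorphic for some subgroup of $X$, then $M=W$. The second way is the next lemma.

\begin{lemma}\label{lem:module}
Let $P$ be a finite group acting $2$-transitively on $\Delta(x)$, and let $r$ be a prime not dividing $q+1$. Assume that the module $I$ of vectors in $\FF_r^{\Delta(x)}$ with coordinate sum zero is irreducible. Let $W=\prod_{t\in\Delta(x)}A_t$ be an $\FF_rP$-module whose factors are permuted as the points of $\Delta(x)$ are, and suppose that $P_y$ centralizes $A_y$. Then every submodule of $[W,P]$ which projects onto $A_y$ is large.
\end{lemma}

\begin{proof}
We have $W=A_y\otimes\FF_r^{\Delta(x)}$ and $[W,P]=A_y\otimes I$. By $2$-transitivity the endomorphism ring of $\FF_r^{\Delta(x)}=\FF_r\oplus I$ has dimension $2$, so that of $I$ is $\FF_r$. Hence each submodule of $A_y\otimes I$ is of the form $A\otimes I$ with $A\le A_y$. If it projects onto $A_y$, it is $A_y\otimes I$, which is large.
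\end{proof}

\section{$F$ is not a unitary, Suzuki or Ree group}

The aim of this section is the following result. It includes the groups $\ASL_2(3)$ and $\AGL_2(3)$ of degree $9$, which we regard as $\mathrm{PGU}_3(2)$ and $\mathrm{P}\Gamma\mathrm{U}_3(2)$.

\begin{proposition}\label{prop:rank1}
The group $F$ does not have socle $\PSU_3(m)$, $\Sz(m)$ or $\Ree(m)'$ in the natural action of degree $m^3+1$, $m^2+1$ or $m^3+1$ respectively. Nor is it $\ASL_2(3)$ or $\AGL_2(3)$ of degree $9$.
\end{proposition}

For the rest of the section assume that $F$ is one of these groups. Let $p$ be the prime dividing $m$, with $p=2$ in degree $9$. We use the following standard description of the point stabilizer; see \cite[Section 7.7]{DM}.

\begin{lemma}\label{lem:borel}
We have $B=U\rtimes B_0$, where $U=O_p(B)$ is non-abelian and regular of order $q$, and $B_0$ is the stabilizer in $F$ of two points. Moreover, one of the following holds.
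\begin{enumerate}[(i)]
\item $F\cong\Ree(3)$, $|U|=27$ and $|B_0|=2$.
\item $U/\Phi(U)$ is the additive group of a field $k$, on which $B_0$ acts faithfully as a subgroup of $\GaL_1(k)$. The group $B_0\cap\GL_1(k)$ is non-trivial and irreducible over $\FF_p$.
\end{enumerate}
\end{lemma}

In case (ii) it follows that $B_0$ has a normal $p$-complement $S$, that $S$ is irreducible on $U/\Phi(U)$, that $U=[U,S]$, and that $|B_0:S|<|U:\Phi(U)|$.

\begin{lemma}\label{lem:c3}
We have $c\ge 3$.
\end{lemma}

\begin{proof}
Let $w\in\Delta(y,x)$, identify $B_{x_1,x_2}$ with $B$, and let $L$ be the group induced by $G_{w,x_0,x_1,x_2}$ on $\Delta(x_1,x_2)$. Then $|B:L|$ divides $q^2$, and $L$ is transitive because $s\ge 4$. The actions on $\Delta(x_0)$ and $\Delta(x_1)$ embed $G_{w,x_0,x_1,x_2}/D_2$ in $B_0\times B_0$. So $C_2\nl L$, and $L/C_2$ is a section of $B_0\times B_0$.

If $F\cong\Ree(3)$, then $27$ divides $|L|$ and $L/C_2$ is a $2$-group, so $U\le C_2$.

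Otherwise $S\le LU$, as $L$ has $p$-power index in $B$. Hence $S$ normalizes $(L\cap U)\Phi(U)$. If $L\cap U\le\Phi(U)$, then $|L|_p\le|\Phi(U)|\,|B_0:S|<q$, contrary to the transitivity of $L$. Thus $(L\cap U)\Phi(U)=U$, which gives $US\le L$. Since $L/C_2$ has a normal $p$-complement, the images of $U$ and $S$ in it commute. So again $U=[U,S]\le C_2$.

In both cases $C_2$ is transitive. As $D_2\le G_{x_1}^{[1]}$, so is $C_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rank1}]
Suppose first that $C_c$ is a $p$-group. Then $C_2$ is a $p$-group by Lemma~\ref{lem:prop}, and so $C_2\le U$. As $C_{c-1}\le C_2$ is transitive, $C_2=C_{c-1}=U$. Lemma~\ref{lem:descent} now gives $|U:U'|\ge q$, whereas $U$ is non-abelian of order $q$.

So $C_c$ is not a $p$-group. In case (ii) of Lemma~\ref{lem:borel}, $C_c\cap U$ is a proper $B$-invariant subgroup of $U$, and so lies in $\Phi(U)$. Then $C_c$ centralizes $U/\Phi(U)$, which forces $C_c\le U$, a contradiction. Hence $F\cong\Ree(3)$ and $|C_c|$ is even. The transitive group $C_{c-1}\ge C_c$ then has order $54$, so $C_2=C_{c-1}=B$. But $|B:B'|\le|B:U'|=18<q$, again contrary to Lemma~\ref{lem:descent}.
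\end{proof}

\section{$F$ is not a linear group of dimension at least $3$}

Here we prove

\begin{proposition}\label{prop:linear}
The group $F$ does not have socle $\PSL_n(m)$ with $n\ge 3$, acting on the points of a projective space.
\end{proposition}

Assume the contrary throughout this section. For a $1$-arc $(u,v)$ let $\mathcal L_{u,v}$ be the set of lines of the projective space $\Delta(v)$ which pass through the point $u$. Let $B^\circ$ be the kernel of $B$ on $\mathcal L_{x,y}$. It is solvable, and $\PSL_{n-1}(m)\le B/B^\circ\le\mathrm P\GaL_{n-1}(m)$. Since $s\ge 3$,
\begin{equation}\label{eq:lines}
H_y\text{ is transitive on }\mathcal L_{y,x}\times\mathcal L_{x,y}.
\end{equation}

\begin{lemma}\label{lem:L32}
We have $(n,m)\ne(3,2)$.
\end{lemma}

\begin{proof}
Otherwise $q=6$ and $B\cong\Sym(4)$. The subgroup $\Alt(4)$ is transitive, so $C_c$ is a $2$-group. By Lemma~\ref{lem:prop}, $G_{x,y}^{[1]}$ is a pro-$2$ group. As $G_{x,y}/G_{x,y}^{[1]}$ embeds in $B\times B$, the Sylow $3$-subgroups of $G_{x,y}$ have order at most $9$. But $|G_{x,y}:G_{x_0,\dots,x_4}|=6^3$.
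\end{proof}

\begin{lemma}\label{lem:L33}
We have $(n,m)=(3,3)$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lem:L32}, $S=\PSL_{n-1}(m)$ is simple. The group $B^{(\infty)}\cong m^{n-1}{:}\SL_{n-1}(m)$ is transitive, and it lies in every normal subgroup of $B$ which is not contained in $B^\circ$.

Assume that $C_1\not\le B^\circ$. Then $\pi_y(X^{(\infty)})=B^{(\infty)}$. Also $J\not\le X$, so $B^{(\infty)}\le\pi_y(J\cap H_y)$ by Lemma~\ref{lem:normal}(i). As $B^{(\infty)}$ is perfect, $Y=X^{(\infty)}$ violates Lemma~\ref{lem:small}.

Thus $C_1\le B^\circ$, and $H_y/X\cong B$ acts on both $\mathcal L_{y,x}$ and $\mathcal L_{x,y}$. Both images are almost simple with socle $S$, and $B$ has only one non-abelian composition factor. So both actions have the solvable radical as their kernel. An automorphism of $S$ maps point stabilizers to point or hyperplane stabilizers. Therefore, as an $S$-set, $\mathcal L_{x,y}$ is the set of points or the set of hyperplanes of the projective space $\mathcal L_{y,x}$. In either case $S$ has two orbits of different lengths on $\mathcal L_{y,x}\times\mathcal L_{x,y}$. This contradicts \eqref{eq:lines}.
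\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
By Lemma~\ref{lem:L33}, $F\cong\PSL_3(3)$ and $B\cong\AGL_2(3)$. The normal subgroups of $B$ are the terms of its derived series,
$$B>\ASL_2(3)>3^2{:}\mathrm Q_8>B^\circ>3^2>1,$$
and the first three are transitive. Let $N$ be minimal among the normal subgroups of $H$ not contained in $X$. Put $Y=N\cap X$ and $K_t=\pi_t(Y)$. Then $N$ is perfect and $N/Y\cong\PSL_3(3)$. The Schur multiplier of $\PSL_3(3)$ is trivial \cite{Atlas}, so $Y=[Y,N]$. Write $P_t=(N\cap H_t)/Y\cong\AGL_2(3)$.

\step{1}{$K_y$ is transitive, $N\le J$, and $\pi_t(Y\cap T_u)=K_t$ whenever $t\ne u$.}

Suppose that $K_y\le B^\circ$. Then $P_y$ acts on $\mathcal L_{x,y}$, and it does so transitively by Lemma~\ref{lem:normal}(i). The group $\AGL_2(3)$ has only one transitive action of degree $4$, so $N\cap H_y$ has orbits of lengths $4$ and $12$ on $\mathcal L_{y,x}\times\mathcal L_{x,y}$. This contradicts \eqref{eq:lines}. Hence $K_y$ and $C_1$ are transitive. So $J\not\le X$, and $N=[N,J]\le J$ by minimality. Lemma~\ref{lem:normal}(ii) now gives $Y=[Y,N]\le Y^*$, which is the last claim.

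\step{2}{$K_y=3^2{:}\mathrm Q_8$.}

Otherwise $K_y\ge\ASL_2(3)$. Apply Lemma~\ref{lem:small} to the term of the derived series of $Y$ which induces $3^2{:}\mathrm Q_8$. We get $r=2$, and each $A_t$ is an irreducible $Y$-module of order $4$. For $t\ne u$ the group $Y\cap T_u$ centralizes $A_u$, and by $(\mathbf 1^\circ)$ it does not centralize $A_t$. So the $A_t$ are pairwise non-isomorphic and $M=W$, a contradiction.

\medskip

Now apply Lemma~\ref{lem:small} to $Y$ itself. Again $r=2$ and $|A_t|=4$. This time $W$ is a module for $N/Y$, and $M=[M,N]$. The group induced by $P_y$ on $A_y$ is normal in $B/K_y\cong\Sym(3)$ and is a quotient of $\AGL_2(3)$. So it is trivial or $\Sym(3)$.

Suppose that it is trivial. As $2$ has order $12$ modulo $13$, the module $I$ of Lemma~\ref{lem:module} is irreducible for $N/Y$. That lemma shows that $M$ is large, a contradiction.

So $P_t$ induces $\Sym(3)$ on $A_t$ for every $t$. Let $O=O_3(P_y)$, the group of order $9$ formed by the transvections with centre $y$. It centralizes $A_y$. For $t\ne y$, the group $O\cap P_t$ has order $3$ and does not lie in $O_3(P_t)$, so it fixes no non-zero vector of $A_t$. Therefore $\sum_{g\in O}g$ acts on $W$ as the projection onto $A_y$. It follows that $A_y\le M$, and so $M=W$. This final contradiction proves the proposition.
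\end{proof}

\section{$F$ is not an affine group}

For finite stabilizers, affine local actions were treated by Weiss \cite{WeissAffine} by means of factorization theorems. Our proof of the next result takes place inside $H$.

\begin{proposition}\label{prop:affine}
The group $F$ has no regular elementary abelian normal subgroup.
\end{proposition}

Assume in this section that $V$ is such a subgroup, of order $p^f=q+1$. Then $p^f\ge 5$ by Lemma~\ref{lem:Cc}, and $B\cong F_y$ is a subgroup of $\GL(V)$ which is transitive on the non-zero vectors.

\begin{lemma}\label{lem:hering}
At least one of the following holds.
\begin{enumerate}[(i)]
\item $B\le\GaL_1(p^f)$.
\item $B^{(\infty)}$ is quasisimple and transitive.
\item $B$ has no composition factor of order $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Hering's classification of transitive linear groups, as stated in \cite[Appendix 1]{Liebeck}. The groups of degree $9$ which contain $\SL_2(3)$ are excluded by Proposition~\ref{prop:rank1}. Apart from these and the groups in (i), there are three kinds.

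In the first, $B^{(\infty)}$ is a transitive quasisimple group $\SL_n(m)$, $\Sp_{2n}(m)'$, $\mathrm G_2(m)'$, $\Alt(7)$ or $\SL_2(13)$, and (ii) holds. In the second, $f=2$ and $B$ normalizes $\mathrm Q_8$ with $p\in\{5,7,11,23\}$, or normalizes $\SL_2(5)$ with $p\in\{11,19,29,59\}$. Here $p$ does not divide $|B|$. In the third, $p^f=3^4$ and $B$ normalizes $2^{1+4}$ or $\SL_2(5)$. Here every composition factor of $B$ is $\mathrm C_2$, $\mathrm C_5$ or $\Alt(5)$. So (iii) holds for the second and third kinds.
\end{proof}

Let $N$ be minimal among the normal subgroups of $H$ not contained in $X$, and put $P=N\cap X$.

\begin{lemma}\label{lem:N}
The following hold.
\begin{enumerate}[(i)]
\item $NX/X=V$, and $\pi_y(P)$ and $C_1$ are transitive.
\item $N\le J$.
\item If $P_1\le P$ is normal in $H$ and $N/P_1$ is nilpotent, then $N/P_1$ is a $p$-group.
\item Case (ii) of Lemma~\ref{lem:hering} does not occur.
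\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$. As $V$ is the unique minimal normal subgroup of $F$, the minimality of $N$ gives $NX/X=V$. So $N\cap H_y=P$, and Lemma~\ref{lem:normal}(i) applies.

\medskip\noindent
$(ii)$. By (i), $JX/X$ is $2$-transitive, so $[V,JX/X]=V$. Minimality gives $N=[N,J]\le J$.

\medskip\noindent
$(iii)$. The preimage of the Sylow $p$-subgroup of $N/P_1$ is normal in $H$ and covers $V$, so it equals $N$.

\medskip\noindent
$(iv)$. Suppose that $B^{(\infty)}$ is quasisimple and transitive. The normal subgroup $\pi_y(P)$ of $B$ either contains $B^{(\infty)}$ or centralizes it. In the second case the field $\mathrm{End}_{B^{(\infty)}}(V)$ contains a transitive group, so it has order $p^f$ and $B^{(\infty)}$ is abelian, which is absurd. Hence $\pi_y(P^{(\infty)})=B^{(\infty)}$. By (ii), $Y=P^{(\infty)}$ then violates Lemma~\ref{lem:small}.
\end{proof}

Put $Y=O^p(P)$ and $K_t=\pi_t(Y)=O^p(\pi_t(P))$. The number of orbits of $K_y$ is a power of $p$ dividing $q$, so $K_y$ is transitive. Since $Y\le J$, Lemma~\ref{lem:small} applies. Let $r$, $A_t$, $W$ and $M$ be as in that lemma. Then $r\ne p$, because $K_y$ has no quotient of order $p$.

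The group $P$ acts on $W$ through the $p$-group $P/Y$. So $A_t=A_t^+\times A_t^-$, where $A_t^+=C_{A_t}(P)$ and $A_t^-=[A_t,P]$. Likewise $M=M^+\times M^-$, where $M^\pm$ is an $H$-submodule of $W^\pm=\prod_tA_t^\pm$ which projects onto each factor.

\begin{lemma}\label{lem:Mplus}
The module $M^+$ is large in $W^+$. Consequently $M^-$ is not large in $W^-$.
\end{lemma}

\begin{proof}
Let $P_1$ be the preimage in $Y$ of $[M^+,N]M^-$. Then $P_1\nl H$, and $Y/P_1$ is an $r$-group in the centre of $N/P_1$. As $N/Y$ is a $p$-group, $N/P_1$ is nilpotent. So $P_1=Y$ by Lemma~\ref{lem:N}(iii), which means that $M^+=[M^+,N]$.

The group $NT_y$ is $2$-transitive on $\Delta(x)$. Its point stabilizer $PT_y$ centralizes $A_y^+$. Over the algebraic closure of $\FF_r$, the module $I$ of Lemma~\ref{lem:module} is the sum of the non-trivial linear characters of $V$, each occurring once. A linear group has equally many orbits on $V$ and on its dual, so $T_y$ permutes these characters transitively. Thus $I$ is irreducible for $NT_y$, and Lemma~\ref{lem:module} applies.
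\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:affine}]
By Lemma~\ref{lem:Mplus}, $A_y^-\ne 1$. So $\pi_y(P)>K_y$, and $B$ has a composition factor of order $p$. Lemmas~\ref{lem:hering} and~\ref{lem:N}(iv) give $B\le\GaL_1(p^f)$, and $p$ divides $f$. Since $[K_y,\pi_y(P)]\le B'$ is cyclic, each $A_t^-$ has order $r$. Thus $X$ acts on $A_t^-$ through a homomorphism $\eta_t:X\to\FF_r^\times$, which is non-trivial on $P$.

If the $\eta_t$ were pairwise distinct, we would have $M^-=W^-$. So two of them coincide, and by $2$-transitivity they are all equal to a single $H$-invariant homomorphism $\eta$. In particular $[X,H]\le\ker\eta$. Put $P_1=P\cap\ker\eta$, $\overline N=N/P_1$ and $\overline P=P/P_1$. Then $[N,X]\le P_1$, so $F$ acts on the $p$-group $\overline N$. It centralizes the non-trivial cyclic subgroup $\overline P$, and $\overline N/\overline P\cong V$.

Let $S=F_y\cap\GL_1(p^f)$. The index $|F_y:S|$ divides $f$, while $q$ divides $|F_y|$ and is prime to $p$. Hence
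\begin{equation}\label{eq:S}
|S|\ge\frac{p^f-1}{f/p}>1.
\end{equation}

Suppose that $\overline N$ is abelian. Then $V$ acts trivially on $\overline N$, and $\overline N=\overline P\times[\overline N,S]$ by coprime action. The preimage of $[\overline N,S]$ is a proper subgroup of $N$ which is normal in $H$ and not contained in $X$. This contradicts the choice of $N$.

So commutation in $\overline N$ defines a non-zero $S$-invariant bilinear form $V\times V\to\FF_p$. A generator $\omega$ of $S$ has eigenvalues $\omega^{p^i}$, $0\le i<f$, on $V$. The existence of the form gives $\omega^{p^i+p^j}=1$ for some $i$ and $j$, and hence $\omega^{p^k+1}=1$ for some $k$ with $0\le k\le f/2$. Thus $|S|\le p^{f/2}+1$. Writing $f=pe$, we obtain from \eqref{eq:S} that
$$2^e\le p^{pe/2}\le e+1.$$
This forces $e=1$ and $p=2$, whereas $p^f\ge 5$.
\end{proof}

\section{Proof of the main theorem}

We can now dispose of the Main Hypothesis.

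\begin{lemma}\label{lem:none}
No $G$-graph satisfies the Main Hypothesis.
\end{lemma}

\begin{proof}
Suppose that $\Delta$ does. By Proposition~\ref{prop:affine}, $F$ is almost simple. We use the classification of the almost simple $2$-transitive groups \cite[Section 7.7]{DM}. After Propositions~\ref{prop:rank1} and~\ref{prop:linear}, the following remain.
\begin{itemize}
\item[-] The socle of $F$ is $\Alt(q+1)$, $\PSL_2(q)$ or a Mathieu group. Then $B$ is primitive.
\item[-] The socle of $F$ is $\Sp_{2n}(2)$ of degree $2^{n-1}(2^n\pm1)$ with $n\ge 3$, $\PSL_2(11)$ of degree $11$, $\Alt(7)$ of degree $15$, $\mathrm{HS}$ of degree $176$ or $\mathrm{Co}_3$ of degree $276$. Then $B$ is almost simple with transitive socle, namely $\Omega_{2n}^\pm(2)$, $\Alt(5)$, $\PSL_3(2)$, $\PSU_3(5)$ or $\mathrm{McL}$ respectively.
\end{itemize}
In every case all non-trivial normal subgroups of $B$ are transitive. This contradicts Lemma~\ref{lem:Cc}.
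\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\widetilde\Delta$ be the universal covering tree of $\Delta$, and let $\widetilde G$ be the group of all lifts to $\widetilde\Delta$ of elements of $G$. The vertex stabilizers of $\widetilde G$ are isomorphic to those of $G$. For each $s$, the group $\widetilde G$ is transitive on the $s$-arcs of $\widetilde\Delta$ if and only if $G$ is transitive on those of $\Delta$. The closure of $\widetilde G$ has the same orbits on arcs as $\widetilde G$. If $G$ were intransitive on the $s$-arcs for some $s$, this closure would satisfy the Main Hypothesis. By Lemma~\ref{lem:none}, $G$ is therefore transitive on the $s$-arcs for every $s$.

If $\Delta$ had a cycle of length $n$, then some $n$-arc would end at its initial vertex. Changing its last step would give an $n$-arc which does not. So $\Delta$ is a tree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weiss}]
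Let $\Delta$ be $s$-transitive with $s\ge 4$. By Theorem~\ref{thm:main} the vertex stabilizers are finite. The group $\widetilde G$ above is then finitely generated and virtually free, and so it is residually finite. Factoring out a suitable normal subgroup of finite index gives a finite thick graph with an $s$-transitive group. So $s\le 5$ or $s=7$ by \cite{Weiss}. An $8$-arc transitive graph is consequently $s$-arc transitive for all $s$, and we have just seen that it is then a tree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tree}]
By \cite[Lemma 3.1.1]{BM}, a closed subgroup is $2$-transitive on the ends if and only if each vertex stabilizer is transitive on every sphere about its vertex. For a vertex transitive group this means $s$-arc transitivity for all $s$, so the first statement follows from Corollary~\ref{cor:weiss}.

Fix an $8$-arc $\alpha$ starting at $x$. A subgroup is transitive on the $8$-arcs if and only if it meets $\{g\mid\alpha^g=\beta\}$ for each of the finitely many $8$-arcs $\beta$ which start at $x$ or at a neighbour of $x$. These sets are compact and open in $\Aut(\Delta)$, and meeting a compact open set is an open and closed condition in the Chabauty topology \cite[Lemma 2.5]{CR}.
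\end{proof}

We close by showing that Theorem~\ref{thm:main} fails for $3$-arc transitive groups. The example is a subgroup of one of the universal groups of Burger and Mozes \cite{BM}.

\begin{example}\label{ex:sharp}
Let $\Delta$ be the tree of valency $5$. Colour its edges with the elements of $\FF_5$ so that every colour occurs at every vertex. An automorphism $g$ induces at each vertex $v$ a permutation $\sigma(g,v)$ of the colours. Let $G$ be the group of all $g$ such that every $\sigma(g,v)$ lies in $\AGL_1(5)$, and the sign of $\sigma(g,v)$ is constant on each of the two parts of the bipartition.

The colour preserving automorphisms lie in $G$, so $G$ is vertex transitive. The stabilizer of a colour in $\AGL_1(5)$ is regular on the other colours and contains two permutations of each sign. So any two elements of $\AGL_1(5)$ which agree on the colour of an edge $\{x,y\}$ can be prescribed as $\sigma(g,x)$ and $\sigma(g,y)$, and there are then two choices at each further vertex. Hence $G$ is $3$-arc transitive and has infinite vertex stabilizers.

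If $g\in G$ fixes a $3$-arc, then $\sigma(g,v)=1$ at its two inner vertices. So all the $\sigma(g,v)$ are even, and the stabilizer of the $3$-arc has two orbits on its four continuations. Thus $\Delta$ is a $3$-transitive $G$-graph.
\end{example}

\bigskip\noindent
\emph{Mathematics Subject Classification (2020)} 20B25, 20E08, 05C25, 05C63, 22D05\\
Keywords: $s$-arc transitive graphs, groups acting on trees, profinite vertex stabilizers

\end{document}
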